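\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\s}{\mathfrak{s}}
\newcommand{\tk}{\mathfrak{t}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PD}{\operatorname{PD}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\cpbar}{\overline{\mathbb{CP}}{}^2}
\newcommand{\spinc}{spin$^c$ }
\newcommand{\OS}{Ozsv\'ath-Szab\'o}

\begin{document}

\title[Comparison theorems for 4-manifold invariants]{Comparison Theorems for Ozsv\'ath-Szab\'o and Seiberg-Witten 4-manifold Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Ozsv\'ath and Szab\'o that their invariant of a closed \spinc 4-manifold with $b^+\geq 2$ equals the Seiberg-Witten invariant. The equality holds over the integers, up to the overall sign that their definition leaves open. We also compare the two theories on cobordisms: if a \spinc cobordism has $b_1=0$ and torsion Chern class on its ends, then the maps it induces on reduced Heegaard Floer and monopole Floer homology are isomorphic over $\Q$. The proofs show that these 4-dimensional invariants can be recovered from the action of first homology on the Floer homology of one auxiliary 3-manifold, to which the theorem of Kutluhan, Lee and Taubes applies. One consequence is the conjecture of Jabuka and Mark that symplectic 4-manifolds have {\OS} simple type.
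\end{abstract}

\maketitle

\section{Introduction}

The Seiberg-Witten invariants of a smooth 4-manifold count solutions of a system of elliptic equations \cite{witten}. The invariants of Ozsv\'ath and Szab\'o \cite{OS3} count holomorphic triangles associated with a handle decomposition, and were conjectured from the outset to give the same integers. The evidence has come from proving parallel theorems in the two settings. Examples are the nonvanishing theorem for symplectic manifolds \cite{OSsymp}, the fiber sum formulae of Jabuka and Mark \cite{JM}, and the knot surgery formula \cite{mark}. These verify the conjecture for many families of manifolds.

In dimension three the comparison is complete. Kutluhan, Lee and Taubes \cite{KLT} proved that Heegaard Floer homology is isomorphic to the monopole Floer homology of Kronheimer and Mrowka \cite{KM}. A second route combines the work of Colin, Ghiggini and Honda \cite{CGH} with that of Taubes \cite{taubesECH}. These isomorphisms are not known to commute with the maps induced by general cobordisms (see \cite{iida} for a recent discussion), so they have not settled the 4-dimensional question.

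The isomorphism of \cite{KLT} does commute with the action of the first homology of the 3-manifold. We show that this is enough. No new analysis is involved: we use only the statement of that theorem, together with standard properties of the two theories.

\subsection{Statement of results for closed 4-manifolds}
For a manifold $X$ put $\A(X)=\Z[U]\otimes\Lambda^*(H_1(X)/\mathit{torsion})$, with $U$ in degree 2 and $H_1(X)$ in degree 1. If $X$ is a closed oriented 4-manifold with $b^+(X)\geq2$ and $\s$ is a \spinc structure, the two invariants are linear functions
\[
\Phi_{X,\s},\ SW_{X,\s}:\A(X)\to\Z .
\]
The first is defined only up to sign. For the second we use the conventions of \cite{KM}. Both vanish outside the degree $d(\s)=\frac14(c_1(\s)^2-2\chi(X)-3\sigma(X))$.

\begin{theorem}\label{closedthm}
Let $X$ be a closed, connected, oriented smooth 4-manifold with $b^+(X)\geq2$. For every \spinc structure $\s$ on $X$,
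\[
\Phi_{X,\s}=\pm SW_{X,\s}
\]
as integer-valued functions on $\A(X)$.
\end{theorem}

There is no hypothesis on $\pi_1(X)$ or on $d(\s)$, and \spinc structures that differ by torsion are treated separately.

\subsection{Cobordism maps and relative invariants}
The same argument compares the two theories on manifolds with boundary.

\begin{theorem}\label{cobthm}
Let $(W,\s)$ be a connected \spinc cobordism between connected 3-manifolds $Y_0$ and $Y_1$. Assume that $b_1(W)=0$ and that $\tk_i=\s|_{Y_i}$ has torsion Chern class for $i=0,1$. Then there are isomorphisms of graded $\Q[U]$-modules
\[
\Theta_i:HF_{red}(Y_i,\tk_i;\Q)\to HM_{red}(Y_i,\tk_i;\Q)
\]
such that $\Theta_1\circ F^{HF}_{W,\s}=F^{HM}_{W,\s}\circ\Theta_0$.
\end{theorem}

In particular the two maps have the same rank in every degree. The intersection form of $W$ is arbitrary.

\begin{cor}\label{relcor}
Let $(Z,\s)$ be a connected \spinc 4-manifold with connected boundary $Y$, such that $b^+(Z)\geq1$, $b_1(Z)=0$, and $c_1(\s)|_Y$ is torsion. Then some isomorphism of graded $\Q[U]$-modules $HF_{red}(Y,\s|_Y;\Q)\to HM_{red}(Y,\s|_Y;\Q)$ carries one relative invariant of $(Z,\s)$ to the other.
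\end{cor}

The isomorphisms in Theorem \ref{cobthm} depend on $(W,\s)$. We do not prove that one choice works for all cobordisms at once.

\subsection{Examples}
Taubes \cite{taubesST} proved that symplectic 4-manifolds with $b^+\geq2$ have Seiberg-Witten simple type. Theorem \ref{closedthm} therefore proves Conjecture 1.3 of \cite{JM}.

\begin{cor}
If $X$ is a closed symplectic 4-manifold with $b^+(X)\geq2$, then $\Phi_{X,\s}=0$ whenever $d(\s)\neq0$.
\end{cor}

In the same way, Witten's results \cite{witten} show that $\Phi_{X,\s}$ vanishes if $X$ has a metric of positive scalar curvature. They also show that for a minimal surface of general type with $b^+\geq2$ it is nonzero only for the canonical \spinc structure and its conjugate. For the higher-genus fiber sums of elliptic surfaces considered in \cite{JM}, this was obtained there after summing over rim tori.

\subsection{Method}
Replace the core of a 2-handle by a surface of genus $g$. This adds $2g$ loops $a_i,b_i$ to the first homology of the boundary, and has two effects. First, acting by $a_1\wedge\cdots\wedge a_g$ on the new cobordism map recovers the old map, followed by a split injection. Second, under suitable homological hypotheses and for large $g$, the image of the new map generates all of the Floer homology in the highest degrees. The new map can then be recognized from the module structure alone, and hence so can the old one. We arrange the homological hypotheses by blowing up and removing surfaces.

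Several ingredients have precedents. The relative invariant of $\Sigma\times D^2$ is identified as a top generator in \cite{JM}, where the action of $H_1(\Sigma)$ is used to recover the invariant of a surface complement. Proposition \ref{drillprop} follows that pattern. Akbulut and Yasui \cite{AY} modify 2-handles at the cost of new 1-handles in order to obtain Stein structures. Our use of surgery on loops to produce split injections is close to the argument for ribbon cobordisms in \cite{DLVW}.

\subsection{Organization}
Section \ref{prelimsec} lists the properties of the two theories that we need and defines stabilization of 2-handles. Section \ref{topsec} contains the Floer homology calculation. Section \ref{nullsec} compares the theories on a class of cobordisms with trivial intersection form, and Section \ref{drillsec} reduces other cobordisms to that class. The results above are proved in Section \ref{proofsec}.

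\section{Preliminaries on the Two Floer Theories}\label{prelimsec}

Manifolds are smooth, compact, connected and oriented. Three-manifolds are closed and carry torsion \spinc structures, which we usually omit from the notation. Submanifolds carry the restricted \spinc structure. The outgoing end of a cobordism $W$ is $\partial_+W$, and $\PD:H_2(W)\to H^2(W)$ is the map given by Poincar\'e duality. On a blow-up $\widetilde W=W\#k\cpbar$ we always extend $\s$ so that $c_1$ takes the value $\pm1$ on each exceptional sphere.

\subsection{Formal properties}
Let $\HH$ stand for either $HF$ or $HM$. Here $HM^-$, $HM^\infty$ and $HM^+$ denote the ``from,'' ``bar'' and ``to'' groups of \cite{KM}. Coefficients are integers, and a subscript $\Q$ indicates the tensor product with $\Q$. The groups are finitely generated in each degree, and $\HH^-$ is bounded above. The image of the map $\tau:\HH^+\to\HH^-$ is written $\HH_{red}$. It is finitely generated, and consists of the elements killed by a power of $U$.

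We normalize the rational gradings so that they agree in the two theories for $S^3$ and satisfy (P1) below. A sign $\pm$ in an identity between maps depends at most on the parity of the degree. The following properties are in \cite{OS3,OSsymp} for $HF$, and in \cite[\S\S3, 22--28, 39.3]{KM} and \cite{witten} for $HM$. As in \cite{JM}, we use the integral Heegaard Floer theory of \cite{OS3}.

\begin{itemize}
\item[(P1)] A cobordism $(W,\s)$ from $Y_0$ to $Y_1$ and a homogeneous $\alpha\in\A(W)$ give $U$-linear maps $F_{W,\s}(\alpha):\HH^\circ(Y_0)\to\HH^\circ(Y_1)$, compatible with the long exact sequences, of degree
\[
\tfrac14\bigl(c_1(\s)^2-2\chi(W)-3\sigma(W)\bigr)-\deg\alpha .
\]
Acting by an element of $\A(Y_i)$ on either end has the same effect, up to sign, as multiplying $\alpha$ by its image. We write $F_W$ for $F_W(1)$.
\item[(P2)] If $W=W_1\cup_YW_2$, then
\[
F_{W_2}(\alpha_2)F_{W_1}(\alpha_1)=\sum_{v\in\PD(H_2(Y))}\pm F_{W,\s+v}(\alpha_1\alpha_2).
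\]
\item[(P3)] A product cobordism induces $\pm1$. Blowing up changes the maps by at most a sign.
\item[(P4)] Given $\xi\in\HH^+(Y_0)$ and $\alpha$, we have $F_{W,\s}(\alpha)\xi=0$ for all but finitely many $\s$.
\item[(P5)] The group $\HH^+_\Q(Y)$ in degree $e$ is dual to $\HH^-_\Q(-Y)$ in degree $-e-2$. Turning a cobordism upside down gives the adjoint map, up to sign.
\item[(P6)] For a 4-manifold $Z$ with boundary $Y$, let $\psi_Z(\alpha)\in\HH^-(Y)$ be the image of the top generator of $\HH^-(S^3)$ under the map of $Z\setminus B^4$, and put $\psi_Z=\psi_Z(1)$. Suppose $b^+(Z)\geq1$. Then $\psi_Z(\alpha)\in\HH_{red}(Y)$, and there is a homomorphism $\lambda_Z:\HH_{red}(-Y)\to\Z$ sending $\tau\xi$ to the coefficient of the bottom generator of $\HH^+(S^3)$ in $F_{Z\setminus B^4}\,\xi$. If $X=Z_1\cup_YZ_2$ with $b^+(Z_i)\geq1$ and $\PD(H_2(Y))=0$, then $\lambda_{Z_2}(\psi_{Z_1}(\alpha))$ is $\pm\Phi_{X,\s}(\alpha)$ for $HF$ and $\pm SW_{X,\s}(\alpha)$ for $HM$. For the spin structure on $K3$, both invariants take the value $\pm1$ on $\alpha=1$.
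\end{itemize}

Two observations will be used repeatedly. First, suppose that $\PD$ vanishes identically on $W$, as it does on a product. Then every class of square zero in a blow-up $\widetilde W$ has $\PD=0$. So the sum in (P2) has a single term for every composition that takes place inside $\widetilde W$.

Second, suppose that $W=W_1\cup_YW_2$ and that $\gamma\in H_1(W_1;\Q)$ maps to zero in $W$. By the Mayer-Vietoris sequence, $\gamma$ has a lift $\hat\gamma\in H_1(Y;\Q)$ that maps to zero in $W_2$. Thus
\begin{equation}\label{MV}
F_{W_2}\circ\hat\gamma=0 .
\end{equation}

\subsection{The isomorphism for 3-manifolds}

\begin{theorem}[\cite{KLT}]\label{KLTthm}
For each $Y$ there are isomorphisms $HF^\circ(Y)\to HM^\circ(Y)$ over $\Z$ that commute with the long exact sequences and with the action of $\A(Y)$, and that preserve the rational gradings.
\end{theorem}

The Main Theorem of \cite{KLT} asserts this with relative gradings, so a priori the isomorphism shifts degrees by a constant. By \cite{CGH,taubesECH}, together with the results on absolute gradings in \cite{HR,ramos,CG}, the groups $HF^+(Y;\Z/2)$ and $HM^+(Y;\Z/2)$ are isomorphic as absolutely graded groups. They are nonzero and bounded below, so the constant is zero.

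\subsection{One-handles}
Let $u$ and $v$ be the maps $\HH^-(Y)\to\HH^-(Y\#S^1\times S^2)$ induced by a 1-handle and by a 2-handle on a 0-framed unknot. Let $\gamma$ be the class of $S^1\times pt$.

\begin{lemma}\label{onehandle}
In both theories, $u$ induces an isomorphism $\Lambda^*(\gamma)\otimes\HH^-(Y)\to\HH^-(Y\#S^1\times S^2)$. Moreover $\gamma u=v\varphi$, where $\varphi$ is a degree-preserving automorphism of $\HH^-(Y)$ that commutes up to sign with all the maps in {\rm(P1)}.
\end{lemma}

\begin{proof}
The target is abstractly isomorphic to $\Lambda^*(\gamma)\otimes\HH^-(Y)$, with the appropriate grading. This is in \cite{OS2} for $HF$, and follows for $HM$ by Theorem \ref{KLTthm}. Hence $\gamma$ gives an isomorphism from $\operatorname{coker}\gamma$ to $\ker\gamma$, and both groups are abstractly $\HH^-(Y)$.

The 2-handle that cancels $u$ induces a map that vanishes on the image of $\gamma$. So $u$ is a split injection into $\operatorname{coker}\gamma$. Likewise $\gamma v=0$, and the map $\bar u$ of the cancelling 3-handle shows that $v$ is a split injection into $\ker\gamma$. A split injection between isomorphic finitely generated abelian groups is onto. This proves the first claim, and shows that $\gamma u=v\varphi$ for an automorphism $\varphi$.

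Finally, $\varphi=\pm\bar u\gamma u$ is the map of $(Y\times[0,1])\#S^1\times S^3$ with $\gamma$ inserted. Such a summand can be moved from one end of a cobordism to the other.
\end{proof}

Suppose that a cobordism $V'$ has 1-handles $a_1,\dots,a_r$ over which every 2-handle runs algebraically zero times. To \emph{trade} these handles is to replace their dotted circles by 0-framed 2-handles. The result $V''$ has the same ends as $V'$. The new spheres have $\PD=0$, so $\s$ induces a unique \spinc structure on $V''$ whose Chern class vanishes on them. Lemma \ref{onehandle} and (P2) give
\begin{equation}\label{trade}
F_{V'}(\omega\alpha)=\pm\varphi^rF_{V''}(\alpha),\qquad \omega=a_1\wedge\cdots\wedge a_r .
\end{equation}
On the right, $\alpha$ stands for its image under $H_1(V')\to H_1(V')/\langle a_i\rangle=H_1(V'')$.

\subsection{Stabilization of 2-handles}
Let $B_1\subset\#^2S^1\times S^2$ be one component of the Borromean rings, with the other two regarded as dotted circles. Let $B_g$ be the connected sum of $g$ copies of $B_1$. To \emph{stabilize} a 2-handle attached along $K$, we add 1-handles $a_1,b_1,\dots,a_g,b_g$ and replace $K$ by $K\#B_g$, keeping the framing. Equivalently, we replace the handle $D^2\times D^2$ by $\Sigma\times D^2$, where $\Sigma$ has genus $g$ and one boundary component.

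A \emph{stabilization} $V'$ of a cobordism $V$ built from 1- and 2-handles is obtained by stabilizing some of the 2-handles. Adding trivial handles to the cores embeds $V'$ in $V$. The inclusion induces isomorphisms on $H_2$ and $H^2$ with any coefficients.

\begin{lemma}\label{sandwich}
Let $V''$ be obtained from a stabilization $V'$ by trading all the handles $a_i$. Then there are inclusions $V\subset V''\subset V\cup(\text{collar})$, compatible with the \spinc structures.
\end{lemma}

\begin{proof}
Any two Borromean rings form an unlink. So the handles of $V''$ other than the $a_i$ form $V$ with trivial 1-handles $b_i$ added, and this gives the first inclusion. Now attach 2-handles to $V''$ that cancel the $b_i$. The $a_i$ become a split 0-framed unlink, which we cancel with 3-handles. All the handles added to $V$ have then cancelled. Both $V'$ and $V''$ differ from $V$ only inside 4-balls, on which $\s$ is induced by a spin structure, so the \spinc structures correspond.
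\end{proof}

\section{Floer Homology of Stabilized Cobordisms}\label{topsec}

We use the knot complex of $B_g$ computed in \cite[\S9]{OSknot}. It is $\Lambda^*\Z^{2g}\otimes\Z[U,U^{-1}]$ with zero differential. A generator in filtration level $(i,j)$ has degree $i+j$, and $|i-j|\leq g$.

\subsection{A single handle}

\begin{lemma}\label{keylemma}
Let $K\subset Y$ be a framed knot that is either null-homologous with framing $\nu=0$, or rationally null-homologous with rational framing $\nu<0$. Let $W_g$ be the trace of $K\#B_g$. There is a constant $c_0$, independent of $g$, such that for every torsion \spinc structure $\tk$ on $\partial_+W_g$ the map
\[
\sum_\rr F_{W_g,\rr}:\bigoplus_{\rr|_{\partial_+W_g}=\tk}HF^-_\Q(Y\#^{2g}S^1\times S^2,\rr)\to HF^-_\Q(\partial_+W_g,\tk)
\]
is an isomorphism in all degrees greater than $c_0$. Degrees are measured in the target.
\end{lemma}

\begin{proof}
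The mapping cone of the underlying chain map is free and finitely generated in each degree. It therefore suffices to show that its homology with $\Z/2$ coefficients vanishes in high degrees.

We apply the surgery formula of Ozsv\'ath and Szab\'o \cite{OSint,OSrat}. For rationally null-homologous knots in an arbitrary 3-manifold, with absolute gradings, it is contained in \cite[Theorem 1.1]{HL}. Framing zero is treated in \cite[\S4]{OSint}, and for the identification of the cobordism maps see \cite[Theorem 1.1]{OSint} and \cite[\S5]{MT}.

The formula gives a model for $CF^-(\partial_+W_g,\tk)$ in which the map above is induced by the inclusion of a subcomplex. The quotient is a sum of complexes
\[
A_s=CFK^\infty(K\#B_g)\{i<0,\ j<s\},
\]
taken in torsion \spinc structures. If $\nu<0$, the grading of $A_s$ is raised by $(2s-\nu)^2/(4\nu)+5/4$. If $\nu=0$, only $s=0$ occurs, and the grading is raised by $1/2$.

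Choose $\delta$ so that $\deg-i-j\leq\delta$ on all generators of $CFK^\infty(K)$ in the finitely many torsion \spinc structures on $Y$. By the K\"unneth formula \cite[\S5]{OSrat}, the same bound holds on a model for $CFK^\infty(K\#B_g)$, for every $g$. So before the shift, $A_s$ lies in degrees at most $\delta+s$. For $\nu<0$ we have
\[
s+\frac{(2s-\nu)^2}{4\nu}=\frac{s^2}{\nu}+\frac{\nu}{4}<0 .
\]
In both cases we may take $c_0=\delta+2$.
\end{proof}

\subsection{Torsion blocks}
To deal with torsion in first homology we need one more building piece. Let $x$ be a dotted circle, and let $\kappa$ be the closure of the $m$-strand braid $\sigma_1^{-1}\cdots\sigma_{m-1}^{-1}$ with axis $x$.

\begin{definition}
For $m\geq1$, $h\geq0$ and $f\leq-2h-m$, the \emph{block} $Q=Q(m,h,f)$ is obtained from $S^1\times B^3$ by attaching a 2-handle along $\kappa$ with framing $f$ and stabilizing it to genus $h$.
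\end{definition}

Thus $H_2(Q)=0$ and $H^2(Q)=\Z/m$. The loop through the 1-handle $x$ generates the torsion subgroup $\Z/m$ of $H_1(Q)$.

\begin{lemma}\label{blocklemma}
For every \spinc structure on a block $Q$, the map $\A(Q)\otimes\Q\to HF^-_\Q(\partial Q)$ given by $\alpha\mapsto\psi_Q(\alpha)$ is an isomorphism.
\end{lemma}

\begin{proof}
We work over $\Q$, and first show that $HF_{red}(\partial Q)=0$. Let $Y(\infty)$, $Y(0)=\partial Q$ and $Y(1)$ be obtained by giving $x$ the indicated surgery coefficient. Dualizing the surgery triangle for $HF^+$ gives an exact triangle for their completed groups $HF^-$. We may restrict it to torsion \spinc structures, since $H_2$ of all three manifolds is carried by the same surfaces.

The manifold $-Y(1)$ is $(m^2-f)$-surgery on $T_{m,m+1}\#B_h$, and this coefficient is at least twice the genus. Apply the large surgery formula \cite{OSknot}. Since the complex of $B_h$ has no differential, $HF^-(-Y(1))$ is a sum of groups $HF^-$ of large surgeries on the torus knot $T_{m,m+1}$. These have no $U$-torsion, so $HF_{red}(Y(1))=0$. It remains to see that the map from $Y(\infty)$ to $Y(0)$ is zero.

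The manifold $Y(\infty)$ is a large negative surgery on $B_h$. In each \spinc structure its $HF^-$ is $CFK^\infty(B_h)\{i<0\text{ or }j<s\}$. This is the sum of the parts $\{i<0\}$ and $\{j<s\}$, so it is spanned by the images of the maps induced by the trace of $B_h$. Hence it suffices to show that the composite cobordism $W$ from $\#^{2h}S^1\times S^2$ to $Y(0)$ induces zero in every \spinc structure $\rr$.

Attach the handle $x$ first. We then see a hypersurface $\#^{2h+1}S^1\times S^2$ in $W$, containing a sphere $\Sigma$ that has intersection number $m$ with the class of the other handle. So $\PD[\Sigma]$ has infinite order. The class in $H^1$ dual to $\Sigma$ acts trivially on the twisted Floer homology of the hypersurface. The refined composition law \cite[Theorem 3.9]{OS3} therefore gives $F_{W,\rr+\PD[\Sigma]}=\pm F_{W,\rr}$. By (P4) and (P5) these maps vanish. Thus $HF_{red}(\partial Q)=0$.

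Now let $Q'$ be the cobordism from $\#^{2h}S^1\times S^2$ to $\partial Q$ formed by the 1-handle $x$ and the 2-handle. The attaching circle has infinite order in homology, so $Q'$ induces an isomorphism on $HF^\infty$ by \cite[Proposition 9.3]{OS4}. The same holds for $-Q'$, and by duality for the reversed cobordism from $\partial Q$ to $\#^{2h}S^1\times S^2$. Both maps have degree zero. As there is no reduced homology, we obtain degree-preserving injections
\[
HF^-(\#^{2h}S^1\times S^2)\to HF^-(\partial Q)\to HF^-(\#^{2h}S^1\times S^2).
\]
By dimension count they are isomorphisms.
\end{proof}

\begin{lemma}\label{represent}
Let $W$ be a 4-manifold and $z\in H_2(W;\Z/m)$ with $m\geq2$. Some blow-up of $W$ contains a block $Q(m,h,f)$ whose 2-handle represents $z$ modulo $m$. Its loop $x$ represents the Bockstein of $z$, up to sign.
\end{lemma}

\begin{proof}
Represent the Bockstein by a loop, and place $\kappa$ on the boundary of its neighborhood. Then $\kappa$ bounds a connected embedded surface in the complement. This surface defines a cycle modulo $m$ with the same Bockstein as $z$. After changing the surface by an integral class, the cycle represents $z$. A neighborhood of the loop and the surface has the form $Q(m,h,f)$, except that the inequality on $f$ may fail. Blow up, and tube the surface to a curve of degree $m$ in $\cpbar$. This preserves the class modulo $m$ and changes $f+2h$ by $-m^2+(m-1)(m-2)<0$. Repeat as often as needed.
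\end{proof}

\subsection{Several handles}
Call a \spinc cobordism $V$ from $Y_0$ \emph{retractable} if it embeds in a blow-up $E$ of $Y_0\times[0,1]$, relative to $Y_0$ and compatibly with the \spinc structures. In that case $\pi=F_{E\setminus V}$ satisfies $\pi F_V=\pm1$, by (P2) and (P3).

\begin{prop}\label{topprop}
Let $d_0$ be the top degree of $\HH^-_\Q(Y_0)$. Fix $d\leq d_0$ and put $M=d_0-d$. Let $(V,\s)$ be a retractable cobordism from $Y_0$ with the following properties.
\begin{enumerate}
\item There is a boundary sum $V_0$ of $Y_0\times[0,1]$, blocks, and copies of $S^1\times B^3$, such that $V$ is obtained from $V_0$ by attaching 2-handles along knots that are null-homologous in $V_0$.
\item Every $v\in H_2(V)$ with $\PD(v)\neq0$ satisfies $c_1(\s)\cdot v+v^2<-M$.
\end{enumerate}
Then, after handle slides, these 2-handles can be stabilized to give a cobordism $V'$ with the following property in both theories. For any complement $\Gamma$ of $H_1(Y_0;\Q)$ in $H_1(V';\Q)$, the map
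\begin{equation}\label{topmap}
\Lambda^*\Gamma\otimes\HH^-_\Q(Y_0)\to\HH^-_\Q(\partial_+V'),\qquad\beta\otimes y\mapsto F_{V'}(\beta)y,
\end{equation}
is an isomorphism in all degrees $\geq d$. Degrees are measured in the source, with $\Gamma$ in degree $-1$.
\end{prop}

\begin{proof}
The source of \eqref{topmap} is the tensor product of $\Lambda^*H_1(V';\Q)$ and $\HH^-_\Q(Y_0)$ over $\Lambda^*H_1(Y_0;\Q)$. So the choice of $\Gamma$ does not matter.

\emph{Step 1: the framings.} The classes of square zero in $H_2(V)$ are those whose image in $H_2(E)$ has no exceptional component. They form a saturated subgroup containing $H_2(V_0)$, on which $c_1(\s)$ vanishes. By (2) they have $\PD=0$. By (1) the 2-handles give a basis of $H_2(V)/H_2(V_0)$. Slide them so that an initial segment of this basis spans the classes of square zero.

Let $V_i$ be the union of $V_0$ and the first $i$ handles, stabilized to genera $g_1,\dots,g_i$. Put $\partial_i=\partial_+V_i$, and let $K_i\subset\partial_{i-1}$ be the $i$th attaching circle before stabilization. The homological statements that follow do not depend on the genera.

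For a handle in the initial segment, the corresponding class has $\PD=0$, so it comes from the boundary of $V_i$. Thus some surface in $\partial_i$ meets the belt circle algebraically once. This means that $K_i$ is null-homologous with framing zero. For a later handle, $K_i$ is rationally null-homologous. Otherwise a surface in $\partial_{i-1}$ would have square zero and would meet the class of the handle nontrivially, which is impossible in $E$. The framing is negative, because any class that runs over this handle has negative square. Hence Lemma \ref{keylemma} applies to every $K_i$.

\emph{Step 2: Heegaard Floer homology.} Regrade $HF^-_\Q(\partial_i)$ by adding $(2\chi(V_i)+3\sigma(V_i))/4$ to all degrees. Then 1-handles have degree zero, and a 2-handle with \spinc structure $\rr$ has degree $c_1(\rr)^2/4\leq0$. Stabilizing the $i$th handle lowers $\chi(V_i)$ by $2g_i$, so in the new grading the threshold of Lemma \ref{keylemma} drops by $g_i$. We can therefore choose $g_1,g_2,\dots$ in turn so that
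\[
HF^-_\Q(\partial_i,\tk)\cong\bigoplus_{\rr|_{\partial_i}=\tk}\Lambda^*\Q^{2g_i}\otimes HF^-_\Q(\partial_{i-1},\rr)
\]
for all torsion $\tk$, in all degrees $\geq d+c_1(\s)^2/4$. Let $V'$ be the resulting stabilization.

None of these maps raises degree, so the isomorphisms can be composed. In the range of interest, $HF^-_\Q(\partial_+V')$ is thus a direct sum indexed by the compatible sequences of \spinc structures on the handles that end with $\s|_{\partial_+V'}$. Such a sequence is induced by a \spinc structure on $V'\setminus V_0$ that differs from $\s$ by the dual of an element of $H_2(V',V_0)$. By (1), it is the restriction of $\s+\PD(v)$ for some $v\in H_2(V')$.

By Lemma \ref{blocklemma} and the K\"unneth formula, which is natural under cobordisms \cite[\S6]{OS2}, \cite[\S4]{OS4}, the analogue of \eqref{topmap} for $(V_0,\s+\PD(v))$ is an isomorphism in all degrees. So the summand belonging to our sequence is a copy of $\Lambda^*\Gamma\otimes HF^-_\Q(Y_0)$. Relative to the summand belonging to $\s$, its degrees are raised by $c_1(\s)\cdot v+v^2$. If the sequence is not the one induced by $\s$, then $\PD(v)\neq0$, and by (2) the summand lies in degrees less than $d$. The remaining summand is included by the map \eqref{topmap}. This proves the proposition for $HF$.

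\emph{Step 3: monopole Floer homology.} Take $\Gamma$ to be the kernel of $H_1(V';\Q)\to H_1(E;\Q)$. By \eqref{MV} it has a lift $\hat\Gamma\subset H_1(\partial_+V';\Q)$ with $\pi\circ\hat\Gamma=0$. Consider the quotient
\[
\HH^-_\Q(\partial_+V')\big/\hat\Gamma\cdot\HH^-_\Q(\partial_+V')
\]
in degrees $\geq d$. For $HF$ it is isomorphic to $HF^-_\Q(Y_0)$, by Step 2. By Theorem \ref{KLTthm}, for $HM$ it has the same dimension as $HM^-_\Q(Y_0)$ in each degree. The map $F_{V'}$ into this quotient has the left inverse $\pm\pi$, so it is onto. Downward induction on the degree shows that \eqref{topmap} is onto in degrees $\geq d$. Its source and target have equal dimensions there, again by Step 2 and Theorem \ref{KLTthm}.
\end{proof}

\section{Null Cobordisms}\label{nullsec}

\begin{definition}
A \spinc cobordism $Z$ from $Y_0$ to $Y$ is \emph{null} if it is built from 1- and 2-handles, the map $H_1(Y_0)\to H_1(Z)$ is split injective, and $\PD:H_2(Z)\to H^2(Z)$ is zero.
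\end{definition}

All of $H_2(Z)$ then comes from the boundary, so $c_1(\s)$ vanishes on it. We first modify $Z$ so that Proposition \ref{topprop} applies.

\subsection{Handle constructions}
Choose a retraction $H_1(Z)\to H_1(Y_0)$. Slide the feet of the 1-handles around loops in $Y_0$ so that the retraction kills the classes $x_i$ of the 1-handles. The class of an attaching circle is then a combination of the $x_i$ alone. After further slides the 2-handles are of two kinds: handles $e_1,\dots,e_p$ with $[e_i]=m_ix_i$ and $m_i\geq1$, and handles $l_1,\dots,l_q$ with $[l_j]=0$. Draw the 1-handles as dotted circles in a ball in $Y_0$. Each attaching circle is null-homologous in $Y_0$, so linking numbers and framings are integers.

\begin{lemma}\label{embedlemma}
A null cobordism $Z$ has a retractable stabilization $Z_1$.
\end{lemma}

\begin{proof}
We have $H^2(Z,Y_0)=\bigoplus_i\Z/m_i\oplus\Z^q$. This group injects into $H^2(Z)$, because $H^1(Z)\to H^1(Y_0)$ is onto. The handle $l_j$ gives a class in $H_2(Z)$ whose dual is represented by the cochain $\lk(l_j,\cdot)$. Since $\PD=0$, the $l_j$ have zero framings and zero mutual linking numbers, and $m_i$ divides $\lk(l_j,e_i)$.

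Sliding $l_j$ over the dotted circle $x_i$ changes $\lk(l_j,e_i)$ by $\pm m_i$. Sliding $e_i$ over it changes the framing of $e_i$ by $\pm2m_i$. Neither move changes any other entry of the linking matrix. So we may assume that $\lk(l_j,e_i)=0$ and that the framings of the $e_i$ are as negative as we wish.

In a blow-up $E$ of $Y_0\times[0,1]$, assign a signed sum $w(K)$ of exceptional classes to each attaching circle $K$, in such a way that $w(K)\cdot w(K')$ is the linking matrix. To do this take $w(l_j)=0$. For $i\neq k$ let $w(e_i)$ and $w(e_k)$ share $|\lk(e_i,e_k)|$ classes, with suitable signs. Complete $w(e_i)$ with classes used nowhere else; we may assume that there are at least $m_i$ of these.

Each $K$ bounds a connected embedded surface in $E$ which, closed up by a Seifert surface, represents $w(K)$. These surfaces induce the given framings and have algebraic intersection zero with one another. Tubing makes them disjoint. Their neighborhoods, together with a collar of $Y_0$, contain a stabilization $Z_1$ of $Z$.

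The \spinc structure induced from $E$ differs from $\s$ by an element of $\bigoplus_i\Z/m_i\oplus\Z^q$. The $\Z^q$ component is zero, because both Chern classes vanish on the classes of the $l_j$. Changing the sign of $c_1$ on an exceptional class used only by $e_i$ changes the $i$th component by $\pm1$ and leaves the others alone. So the signs can be chosen to make the difference zero.
\end{proof}

\begin{lemma}\label{caplemma}
For every $M$ there is a cobordism $V$ with $Z_1\subset V\subset\widetilde Z_1$ that satisfies the hypotheses of Proposition \ref{topprop}. Here $\widetilde Z_1$ is obtained by attaching a collar to $\partial_+Z_1$ and blowing it up.
\end{lemma}

\begin{proof}
For $i\leq p$, let $\kappa_i$ be a copy of the $m_i$-strand curve $\kappa$ around $x_i$. It is null-homologous in $Z_1$. The kernel of $H_1(\partial_+Z_1)\to H_1(Z_1)$ is generated by meridians of the attaching circles. So after an isotopy in the boundary of the 1-handlebody, crossing the attaching circles as needed, each $\kappa_i$ is null-homologous in $\partial_+Z_1$.

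Push a connected Seifert surface $\Sigma_i$ for $\kappa_i$ into the collar, and blow up the intersection points of these surfaces. Blow up $2N$ further points on each $\Sigma_i$, taking $c_1=1$ on half of the new spheres and $c_1=-1$ on the other half. Let $V$ be the union of $Z_1$ and neighborhoods of the proper transforms. It is retractable because $Z_1$ is.

For large $N$, the 1-handles together with these neighborhoods form a manifold $V_0$ as in (1). The 2-handles of $Z_1$ are attached along knots that are null-homologous in $V_0$.

To check (2), let $v\in H_2(V)$ have exceptional coefficients $n_k$ in $H_2(\widetilde Z_1)$. Then
\[
c_1(\s)\cdot v+v^2=\sum_k(\pm n_k-n_k^2),
\]
and no term is positive. If $v$ runs $t\neq0$ times over $\Sigma_i$, the $2N$ further points contribute $-2Nt^2$, which is less than $-M$ for large $N$. If $v$ runs over no $\Sigma_i$, then it comes from $H_2(Z_1)$ and $\PD(v)=0$.
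\end{proof}

\subsection{Comparison of the two theories}
From now on $\HH$ and $\HH'$ are the two theories, taken in either order. Maps in the second theory carry a prime.

\begin{prop}\label{nullprop}
Let $Z$ be a null cobordism from $Y_0$ to $Y$, and let $\alpha\in\A(Z)$ be homogeneous. There is a degree-preserving $\Z[U]$-linear map $T:\HH^-(Y)\to\HH'^-(Y)$ such that the identity
\begin{equation}\label{factor}
F'_Z(\alpha)y=\pm\,T\,F_Z(\alpha)\,Sy
\end{equation}
holds over $\Q$ in each of the following cases.
\begin{itemize}
\item[(a)] The element $y$ lies in the top degree of $\HH'^-_\Q(Y_0)$. Here $S:\HH'^-(Y_0)\to\HH^-(Y_0)$ is a degree-preserving $\Z[U]$-linear map.
\item[(b)] We have $b_1(Z)=b_1(Y_0)$ and $y\in\HH'_{red}(Y_0)_\Q$. Here $S:\HH'_{red}(Y_0)_\Q\to\HH_{red}(Y_0)_\Q$ is an isomorphism of graded $\Q[U]$-modules, and exchanging the two theories replaces $S$ by $S^{-1}$.
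\end{itemize}
\end{prop}

\begin{proof}
Choose $k$ with $U^k\HH_{red}(Y_0)=0$, and choose $d\leq d_0$ at least $2k$ below every degree occurring in $\HH_{red}(Y_0)$. Let $V$ be given by Lemmas \ref{embedlemma} and \ref{caplemma}, and let $V'$ be given by Proposition \ref{topprop}. Put $Y'=\partial_+V'$.

Two stabilizations have been made, from $Z$ to $Z_1$ and from $V$ to $V'$. Trade the handles $a_i$ of both, and call the result $V''$. Let $r$ be the number of these handles and $\omega$ the product of their classes. Lemma \ref{sandwich}, applied twice, gives
\[
Z\subset V''\subset\widetilde Z,
\]
where $\widetilde Z$ is $Z$ with a blown-up collar attached. Let $j$ and $q$ be the maps induced by $V''\setminus Z$ and $\widetilde Z\setminus V''$. All compositions inside $\widetilde Z$ have a single term, so in both theories
\begin{equation}\label{jq}
F_{V''}(\alpha)=\pm jF_Z(\alpha),\qquad qF_{V''}(\alpha)=\pm F_Z(\alpha).
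\end{equation}
Let $\Theta:\HH^-(Y')\to\HH'^-(Y')$ be the isomorphism of Theorem \ref{KLTthm}, or its inverse. Define
\[
R=q'\,\varphi'^{-r}\,\Theta\,\varphi^r,\qquad T=Rj .
\]
Lift the image of $\alpha$ in $\A(V'')$ to $\A(V')$, and then lift $\omega\alpha$ to an element $\eta\in\A(Y')$. By \eqref{trade}, \eqref{jq}, and the fact that $\Theta$ commutes with $\eta$,
\begin{equation}\label{main}
F'_Z(\alpha)y=\pm q'\varphi'^{-r}\bigl(\eta\cdot F'_{V'}y\bigr)=\pm R\,\varphi^{-r}\bigl(\eta\cdot\Theta^{-1}F'_{V'}y\bigr).
\end{equation}

In case (a), Proposition \ref{topprop} shows that $\Theta^{-1}F'_{V'}y=F_{V'}y_0$ for some $y_0\in\HH^-_\Q(Y_0)$. Applying $\pi$ gives $y_0=\pm Sy$, where $S=\pi\Theta^{-1}F'_{V'}$ is defined over $\Z$. By \eqref{trade} and \eqref{jq}, the right side of \eqref{main} is $\pm RjF_Z(\alpha)Sy$.

In case (b), let $\Gamma$ be the kernel of the composite
\[
H_1(V';\Q)\to H_1(V'';\Q)\to H_1(\widetilde Z;\Q).
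\]
It is a complement of $H_1(Y_0;\Q)$, because $b_1(Z)=b_1(Y_0)$. Lift $\Gamma$ to $H_1(Y';\Q)$, and divide the Floer homology of $Y'$ by the image of its action. By Proposition \ref{topprop}, in degrees $\geq d$ the map $F_{V'}$ identifies the Floer homology of $Y_0$ with this quotient, in both theories. So $\Theta^{-1}$ induces a $U$-linear isomorphism $S$ from $\HH'^-_\Q(Y_0)$ to $\HH^-_\Q(Y_0)$, both taken modulo degrees less than $d$. By the choice of $d$ it restricts to an isomorphism of the reduced groups. Exchanging the theories inverts it.

By construction,
\[
\Theta^{-1}F'_{V'}y=F_{V'}Sy+\sum_iF_{V'}(\gamma_i\beta_i)y_i
\]
for some $\gamma_i\in\Gamma$, $\beta_i\in\Lambda^*\Gamma$ and $y_i\in\HH^-_\Q(Y_0)$. In \eqref{main} the first term gives $\pm TF_Z(\alpha)Sy$, as before. The others give $\pm RF_{V''}(\gamma_i\beta_i\alpha)y_i$. The image of $\gamma_i$ in $H_1(V'';\Q)$ dies in $\widetilde Z$, so by \eqref{MV} it has a lift $\hat\gamma_i\in H_1(Y';\Q)$ with $q'\hat\gamma_i=0$. The element $F_{V''}(\gamma_i\beta_i\alpha)y_i$ lies in the image of $\hat\gamma_i$. Since $\Theta$, $\varphi$ and $\varphi'$ commute with $\hat\gamma_i$ up to sign, $R$ kills it.
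\end{proof}

\section{Removing the Intersection Form}\label{drillsec}

We now replace a general cobordism by a null one that carries the same information.

\begin{prop}\label{drillprop}
Let $(W,\s)$ be a cobordism from $Y_0$ to $Y_1$, and let $\alpha\in\A(W)$ be homogeneous. In each theory fix finitely many homogeneous elements $\xi\in\HH^+(Y_0)$, and suppose that over $\Q$
\begin{equation}\label{hyp}
F_W(\beta\alpha)\xi=0\qquad\text{for all }\beta\in\Lambda^{>0}H_1(W;\Q).
\end{equation}
Then there are a null cobordism $Z$ from $Y_0$ to a manifold $Y$, with $b_1(Z)=b_1(Y_0)+b_1(W)$, and an element of $\A(Z)$, also written $\alpha$, with the following property. There are cobordisms from $Y$ to $Y_1$ and from $Y_1$ to $Y$, inducing maps $G$ and $J$ with $GJ=\pm1$, such that over $\Q$
\begin{equation}\label{GJ}
GF_Z(\alpha)\tau\xi=\pm F_W(\alpha)\tau\xi,\qquad F_Z(\alpha)\tau\xi=\pm JF_W(\alpha)\tau\xi
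\end{equation}
for each of the given $\xi$, in both theories.
\end{prop}

\begin{proof}
Choose $d$ so low that each $F_W(\alpha)\xi$ has degree at most $-d-2$. Let $M\geq0$ be the constant of Proposition \ref{topprop} for $-Y_1$ and $d$. By (P3) we are free to blow up $W$, and we keep the name $W$ when we do so. We will choose a family of disjoint blocks and disk bundles in $W$, which we call the \emph{pieces}.

\emph{Step 1: pieces near $Y_0$.} Write $H_1(Y_0)=\bigoplus_i\Z/m_i$, with $m_i=0$ or $m_i\geq2$. Let $z_i\in H_2(Y_0;\Z/m_i)$ be Poincar\'e dual to the $i$th projection. Represent the $z_i$ in disjoint layers of a collar of $Y_0$. For $m_i\geq2$ use a block, by Lemma \ref{represent}. For $m_i=0$ use the neighborhood of a connected surface. This surface has $\PD=0$, and $c_1(\s)$ vanishes on it.

\emph{Step 2: pieces that detect torsion.} Outside the collar, use Lemma \ref{represent} to choose blocks whose loops $x$ generate the torsion of $H_1(W)$. Make them disjoint by blowing up the intersection points of their surfaces, which only lowers the framings. By the universal coefficient theorem, the torsion of $H^2(W)$ restricts injectively to the union of these blocks. Blow up further so that $c=c_1(\s)$ has $c^2<0$ and $b^-(W)\geq b^+(W)+4$. There will be no more blow-ups.

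\emph{Step 3: pieces that span the intersection form.} Let $L\subset\PD(H_2(W))$ be the subgroup of classes that vanish on the pieces chosen so far. It is torsion-free and of finite index. Its elements are dual to surfaces in the complement of those pieces. The intersection form is nondegenerate on $L\otimes\Q$, and $c\in L\otimes\Q$.

Let $\mathcal S$ be the set of nonzero $v\in L$ such that $F_{W,\s+v}(\beta\alpha)\xi\neq0$ for some $\beta\in\Lambda^*H_1(W)$ and some given $\xi$, in either theory. It is finite by (P4).

We claim that $c^\perp\subset L\otimes\Q$ contains an isotropic subspace of dimension $b^+(W)$ that misses $\mathcal S$. Suppose that such a subspace $I_k$ of dimension $k<b^+(W)$ has been found. The form on $(I_k^\perp\cap c^\perp)/I_k$ is nondegenerate and indefinite, of rank at least 5. By Meyer's theorem it has an isotropic line, and hence infinitely many. Each element of $\mathcal S$ excludes at most one of these lines, so $I_k$ can be enlarged. This proves the claim. Let $I$ be the intersection of the resulting subspace with $L$.

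The form on $I^\perp/I$ is negative definite. Choose classes $u_1,\dots,u_n\in L\cap I^\perp$ that give an orthogonal basis of it over $\Q$. Replace them by large multiples, so that
\begin{equation}\label{long}
t\,c\cdot u_i+t^2u_i^2<-M\qquad\text{for all integers }t\neq0 .
\end{equation}
Represent the $u_i$ and a basis of $I$ by connected surfaces in the complement of the earlier pieces, and make them disjoint by tubing. Their neighborhoods are the remaining pieces. By construction,
\begin{equation}\label{inI}
\text{a class in $\PD(H_2(W))$ that vanishes on all the pieces lies in $I$.}
\end{equation}

\emph{Step 4: the decomposition.} Join the pieces by arcs to a collar of $Y_1$, and call the resulting boundary sum $P$. Regard $P$ as a cobordism starting at $-Y_1$. It satisfies condition (1) of Proposition \ref{topprop}, and it satisfies (2) by \eqref{long}.

It is also retractable, because each piece embeds with its \spinc structure in a blown-up 4-ball. A trivial disk bundle with $c_1=0$ embeds in the ball. A disk bundle of Euler number $-e$ embeds after $e$ blow-ups, representing the sum of the exceptional classes. The choices of signs give every \spinc structure on it with $|c_1|\leq e$, and this suffices by \eqref{long}. A block $Q(m,h,f)$ lies in the disk bundle of genus $h$ and Euler number $f$, as one sees by erasing $x$. Since $|f|\geq m$, all $m$ of its \spinc structures occur.

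Replace $P$ by the stabilization given by Proposition \ref{topprop}, which we embed in $P$. The complement in $W$ has a handle decomposition relative to $Y_0$ with handles of index 1, 2 and 3. Transfer the 3-handles to $P$, where they become 1-handles. Then $P$ is still retractable, and by Lemma \ref{onehandle} the map \eqref{topmap} is still an isomorphism in degrees $\geq d$. None of this changes $H_2(P)$ or $H^2(P)$, with any coefficients. We now have
\[
W=Z\cup_YP,
\]
where $Z$ has only 1- and 2-handles.

\emph{Step 5: $Z$ is null.} The class $z_i$ is homologous in $W$, modulo $m_i$, to a cycle in $P$. The homology defines an element of $H_3(Z,\partial Z;\Z/m_i)=H^1(Z;\Z/m_i)$ that extends the $i$th projection. So $H_1(Y_0)\to H_1(Z)$ is split injective.

If $v\in H_2(Z)$, then its dual in $H^2(W)$ vanishes on $P$, and so lies in $I$ by \eqref{inI}. Classes in $I$ are dual to surfaces in $P$, so they vanish on $Z$. Hence $\PD=0$ on $Z$. The same argument shows that $\PD(H_2(Y))\subset I$ in $H^2(W)$. Since $I\subset c^\perp$, the structure $\s|_Y$ is torsion.

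Finally consider the exact sequence
\[
H_2(W)\to H^2(P,Y_1)\to H_1(Z)\to H_1(W)\to0 .
\]
The surfaces of Step 3 are independent in $L$, while the $b_1(Y_0)$ surfaces of Step 1 have $\PD=0$. So the cokernel of the first map has rank $b_1(Y_0)$. This gives the formula for $b_1(Z)$. The sequence also lets us lift $\alpha$ to $\A(Z)$.

\emph{Step 6: the identities.} Now regard $P$ as a cobordism from $Y$ to $Y_1$, and put $G=F_P$. Let $J$ be induced by the complement of $P$ in the blown-up product $E$ that contains it, with the sign chosen so that $GJ=1$. Let $\Gamma$ be the kernel of $H_1(P;\Q)\to H_1(E;\Q)$. Since $I$ misses $\mathcal S$, (P2) gives
\begin{equation}\label{oneterm}
F_P(\beta)F_Z(\alpha)\xi=\pm F_W(\beta\alpha)\xi\qquad\text{for }\beta\in\Lambda^*\Gamma .
\end{equation}
Consider the element
\[
\zeta=F_Z(\alpha)\xi-JGF_Z(\alpha)\xi\in\HH^+_\Q(Y).
\]
We have $G\zeta=0$. For $\beta\in\Lambda^{>0}\Gamma$ we have $F_P(\beta)J=\pm F_E(\beta)=0$, so $F_P(\beta)\zeta=0$ by \eqref{oneterm} and \eqref{hyp}. By (P5), $\zeta$ pairs trivially with the image of the map \eqref{topmap} for $P$. That map is onto in the relevant degree, by the choice of $d$. Hence $\zeta=0$. Applying $\tau$ to this equation, and to \eqref{oneterm} with $\beta=1$, gives \eqref{GJ}.
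\end{proof}

\section{Proofs of the Comparison Theorems}\label{proofsec}

\subsection{Cobordism maps}

\begin{proof}[Proof of Theorem \ref{cobthm}]
Apply Proposition \ref{drillprop} with $\alpha=1$, choosing the $\xi$ so that the $\tau\xi$ generate the reduced homology of $Y_0$ in both theories. Condition \eqref{hyp} is empty, since $b_1(W)=0$. We obtain a null cobordism $Z$ with $b_1(Z)=b_1(Y_0)$. By \eqref{GJ} and Proposition \ref{nullprop}(b), on rational reduced homology
\[
F'_W=\pm G'F'_Z=\pm G'TF_ZS=\pm(G'TJ)F_WS .
\]
The same holds with the theories exchanged and $S$ replaced by $S^{-1}$.

Let $N=HF_{red}(Y_1)_\Q$ and $N'=HM_{red}(Y_1)_\Q$. After absorbing signs, we have graded $\Q[U]$-linear maps $b:N\to N'$ and $b':N'\to N$ with
\[
bF_W=F'_WS^{-1},\qquad b'bF_W=F_W .
\]
By Fitting's lemma $N=N_1\oplus N_0$, where $b'b$ is invertible on $N_1$ and nilpotent on $N_0$. Split $N'=N'_1\oplus N'_0$ in the same way, using $bb'$. Then $b$ maps $N_1$ isomorphically to $N'_1$, and the image of $F_W$ lies in $N_1$. Since $N\cong N'$ by Theorem \ref{KLTthm}, the Krull-Schmidt theorem gives an isomorphism $N_0\cong N'_0$. Let $\Theta_1$ be the sum of this isomorphism and $b|_{N_1}$, and let $\Theta_0=S^{-1}$.
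\end{proof}

\subsection{Positive disk bundles}
For even $n\geq4$, let $D_n$ be the disk bundle of Euler number $n$ over the surface of genus $n$, with the \spinc structure that has $c_1=0$.

\begin{lemma}\label{findbundle}
Let $(X,\s)$ be a \spinc 4-manifold, and let $\Sigma\subset X$ be a surface with $\Sigma^2>0$ and $c_1(\s)\cdot\Sigma=0$. Every neighborhood of $\Sigma$ contains some $D_n$.
\end{lemma}

\begin{proof}
Take $k$ sections of the normal bundle that meet pairwise in $\Sigma^2$ positive points, and resolve the intersections. The resulting surface has square $n=k^2\Sigma^2$ and genus $n/2+O(k)$. The number $n$ is even because $c_1(\s)$ is characteristic. For large $k$ we can add handles to make the genus $n$.
\end{proof}

\begin{lemma}\label{bundlelemma}
Let $D=D_n$. The following statements hold in both theories.
\begin{enumerate}
\item The element $\psi_D$ lies in the top degree of $\HH^-_\Q(\partial D)$. It generates $\HH_{red}(\partial D)/\mathit{torsion}\cong\Z$ in that degree.
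\item Let $e$ be the bottom degree of $\HH^+_\Q(-\partial D)$. Then $\lambda_D$ is an isomorphism from $\tau(\HH^+_e(-\partial D))/\mathit{torsion}$ to $\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The manifold $\partial D$ is $n$-surgery on $B_n$. In the given \spinc structure, the surgery formula \cite[\S\S4--5]{OSint} involves the complexes $A_s$ with $s\equiv n/2\pmod n$. Since $B_n$ has genus $n$, it reduces to the cone of
\[
A_{-n/2}\oplus A_{n/2}\to CFK^\infty(B_n)\{i<0\}.
\]
Use the grading of the target. Its top degree is $n-2$. It has a single generator there, which represents $\psi_D$. The top degree of $A_{n/2}$ is $n/2-2$, and this becomes $n/2-1<n-2$ in the cone. By symmetry the same holds for $A_{-n/2}$. So $HF^-_\Q(\partial D)$ vanishes above the degree of $\psi_D$ and has rank one in that degree. By Theorem \ref{KLTthm} the same is true for $HM$. By (P5), $\HH^+_e(-\partial D)$ has rank one, and $D$ maps this degree to the bottom degree of $\HH^+(S^3)$.

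In an elliptic $K3$ surface, a section and $n/2+1$ fibers give a surface of square $n$ and genus $n/2+1$. After adding handles we find $D\subset K3$, with a complement $C$ that has $b^+(C)=2$. By (P6),
\[
\lambda_C(\psi_D)=\pm1\quad\text{and}\quad\lambda_D(\psi_C)=\pm1 .
\]
Both statements follow.
\end{proof}

For any embedding of $D_n$ in a 4-manifold we have $\PD(H_2(\partial D_n))=0$, since $H_2(\partial D_n)\to H_2(D_n)$ is zero. Removing $D_n$ does not change $H_1/\mathit{torsion}$.

\begin{proof}[Proof of Corollary \ref{relcor}]
Blow up so that $c_1(\s)^2<0$. There is then a class of positive square orthogonal to $c_1(\s)$, so $Z$ contains some $D=D_n$ by Lemma \ref{findbundle}. Put $W=Z\setminus D$. Then $\psi_Z=\pm F_W\psi_D$ in both theories. Apply Theorem \ref{cobthm} to $W$. By Lemma \ref{bundlelemma}, $\Theta_0$ takes one $\psi_D$ to a nonzero multiple of the other. A multiple of $\Theta_1$ is the required isomorphism.
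\end{proof}

\subsection{Closed 4-manifolds}

\begin{proof}[Proof of Theorem \ref{closedthm}]
By (P3) we may blow up until $c_1(\s)^2<0$. The orthogonal complement of $c_1(\s)$ then contains two orthogonal classes of positive square. Represent them by disjoint surfaces. Lemma \ref{findbundle} gives a decomposition
\[
X=D^{(0)}\cup_{Y_0}W\cup_{Y_1}D^{(1)},
\]
where each $D^{(i)}$ is one of the bundles $D_n$.

Fix $\alpha\in\A(X)=\A(W)$ of degree $d(\s)$. Let $\mathcal I$ and $\mathcal I'$ be the values on $\alpha$ of the invariants of $(X,\s)$ in the theories $\HH$ and $\HH'$. Write $\psi=\psi_{D^{(0)}}=\tau\xi$, with $\xi$ homogeneous. Let $\theta\in\HH_{red}(Y_1)$ be a homogeneous element with $\lambda_{D^{(1)}}(\theta)=1$. Define $\psi'$, $\xi'$ and $\theta'$ in the same way in the other theory. By (P6) and Lemma \ref{bundlelemma}(2), modulo torsion
\[
F_W(\alpha)\psi=\pm\mathcal I\,\theta,\qquad F'_W(\alpha)\psi'=\pm\mathcal I'\,\theta' .
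\]

The element $F_W(\alpha)\xi$ lies in the bottom degree of $\HH^+_\Q(Y_1)$, and likewise for $\xi'$. So \eqref{hyp} holds, and Proposition \ref{drillprop} gives a null cobordism $Z$. By Lemma \ref{bundlelemma}(1), Proposition \ref{nullprop}(a) applies to $y=\psi'$. The map $S$ is defined over $\Z$, is $U$-linear and preserves degree. Hence $S\psi'$ is reduced, and $S\psi'=a\psi$ modulo torsion for some integer $a$. For the same reason $G'TJ\theta=b\,\theta'$ modulo torsion for some integer $b$. Over $\Q$, equations \eqref{GJ} and \eqref{factor} now give
\begin{align*}
\mathcal I'\theta'&=\pm G'F'_Z(\alpha)\psi'=\pm a\,G'TF_Z(\alpha)\psi\\
&=\pm a\,G'TJF_W(\alpha)\psi=\pm ab\,\mathcal I\,\theta' .
\end{align*}
So $\mathcal I'$ is an integer multiple of $\mathcal I$. Exchanging the two theories shows that $\mathcal I$ is an integer multiple of $\mathcal I'$. Therefore
\[
|\Phi_{X,\s}(\alpha)|=|SW_{X,\s}(\alpha)|
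\]
for every $\alpha$ of degree $d(\s)$.

Fix a sign for $\Phi_{X,\s}$. The degree $d(\s)$ part of $\A(X)$ is then the union of the kernels of $\Phi_{X,\s}-SW_{X,\s}$ and $\Phi_{X,\s}+SW_{X,\s}$. A group is never the union of two proper subgroups, so one of these two functions vanishes identically.
\end{proof}

\end{document}
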